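\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[breaklinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\aff}{aff}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}

\begin{document}

\title[Lattice points in rank one symmetric spaces]{A power saving in the lattice point problem for complex, quaternionic and octonionic hyperbolic spaces}
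\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the points of a lattice orbit in a large ball of a complex, quaternionic or octonionic hyperbolic space of real dimension $n\geq4$. Spectral theory bounds the remainder by the volume of the ball to the power $\frac{n}{n+1}$. We lower this exponent for each of these spaces, for every lattice and for all centres. The proof rests on a fourth moment estimate for well-spaced hypersurfaces in a non-degenerate analytic family.
\end{abstract}

\maketitle

\section*{Introduction}

Counting lattice points is one of the oldest applications of the spectral theory of locally symmetric spaces. The usual method smooths the boundary of a ball, estimates the spectral expansion term by term, and bounds the number of points in the remaining shell by positivity. To go further one has to show that lattice points are evenly distributed in shells which are too thin for this method. We do so using three ingredients:
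\begin{enumerate}[(1)]
\item (Geometry) In the spaces under consideration, the intersection of three generic horospheres lies on no fourth one,
\item (Incidence theory) Well-spaced hypersurfaces with this property are in general position near most points,
\item (Harmonic analysis) Oscillating functions carried by hypersurfaces in general position behave like independent random variables up to the fourth moment.
\end{enumerate}
Most of the work goes into (2).

\subsection{Lattice points in hyperbolic spaces}

Let $X$ be the hyperbolic space of dimension $k\geq2$ over $\FF=\CC$, $\mathbb{H}$ or $\mathbb{O}$, where $k=2$ in the last case. We normalize the sectional curvature to fill $[-4,-1]$ and put
\[ q=\dim_\RR\FF-1,\qquad n=\dim_\RR X,\qquad h=n+q-1. \]
Then $4\leq n\leq h\leq\frac{11}{8}n$. The sphere of radius $r$ has area $A(r)=c_n\sinh^{n-1}r\cosh^qr$, which grows like $e^{hr}$.

For a lattice $\Gamma$ in the isometry group of $X$ and $z,w\in X$ let
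\[ N(R)=\#\{\gamma\in\Gamma: d(z,\gamma w)\leq R\}. \]
Below $h^2/4$ the spectrum of the Laplacian on $L^2(\Gamma\backslash X)$ consists of finitely many eigenvalues of finite multiplicity. Let $(\phi_j)$ be an orthonormal basis of eigenfunctions for this part of the spectrum, and let $\varphi_j$ be the spherical function with the same eigenvalue as $\phi_j$. The main term for $N(R)$ is
\[ M(R)=\sum_j\phi_j(z)\overline{\phi_j(w)}\int_0^R\varphi_j(r)A(r)\td r. \]
Bruggeman--Miatello--Wallach~\cite{BMW99} proved that for every $\eps>0$
\begin{equation}\label{eq:BMW}
 N(R)=M(R)+O\big(e^{(\frac{n}{n+1}+\eps)hR}\big).
\end{equation}

\subsection{Estimates of the remainder}

We show that the exponent in \eqref{eq:BMW} is never the true one.

\begin{thmalph}\label{thm:A}
There is a constant $\delta_X>0$, depending only on $X$, such that for every lattice $\Gamma$, all $z,w\in X$ and $R\geq1$:
\[ N(R)=M(R)+O_{\Gamma,z,w}\big(e^{(\frac{n}{n+1}-\delta_X)hR}\big). \]
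\end{thmalph}

The lattice need not be cocompact, torsion-free or arithmetic, and $z=w$ is allowed. For lattices in $\mathrm{PU}(2,1)$ the theorem improves on $e^{16R/5}$, and for the Cayley plane on $e^{352R/17}$.

\subsection{Relation to other results}

For real hyperbolic spaces the exponent $\frac{n}{n+1}$ goes back to Selberg for $n=2$ and to Lax--Phillips~\cite{LP82} in general. Before \cite{BMW99}, the other spaces of rank one were studied by G\"unther~\cite{Gun80} and Miatello--Wallach~\cite{MW92}. We know of no proof in the literature of an exponent below $\frac{n}{n+1}$ in the setting of Theorem~\ref{thm:A}. The preprint \cite{OM} states smaller exponents for $\FF=\CC$. However, its final optimization assumes that changing the radius by $\alpha$ changes the main term by $O(\alpha e^{(h-1)R})$ or less, whereas the constant eigenfunction contributes $\asymp\alpha e^{hR}$. With this term restored, that argument returns the exponent in \eqref{eq:BMW}.

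Recent progress in real hyperbolic space concerns special or generic centres. Chatzakos--Cherubini--Lester--Risager~\cite{CCLR} save a power of the logarithm for the modular group at Heegner points. Chatzakos--Dimakis~\cite{CD} obtain square root cancellation for almost every pair of centres (see also Voskou~\cite{Vos}), by a method which does not apply to a prescribed pair. Our saving is much smaller than theirs, but there is no exceptional set.

In our approach the exponent $\frac{n}{n+1}$ appears as the limit of the $L^2$-method for incidences between points and hypersurfaces, known as the high-low method~\cite{GSW19}. For points and lines this limit is attained by grids, see \cite{CPZ}, so one expects any improvement to depend on non-linearity. Non-linearity is also used, in a different way, in the uncertainty principle of Cohen--Dyatlov~\cite{CoDy}.

\subsection{Strategy of proof}

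Fix an even function $0\leq\zeta\in C_c^\infty(-1,1)$ of integral one and put
\[ N_T(R)=\int N(R+y/T)\zeta(y)\td y. \]
The difference of two such averages is a signed count in a shell of width $2/T$:
\begin{equation}\label{eq:Difference}
 N_{2T}(R)-N_T(R)=\sum_{\gamma\in\Gamma}\omega\big(T(d(z,\gamma w)-R)\big),\qquad \omega(x)=-\int_x^{2x}\zeta(y)\td y.
\end{equation}
Here $\omega$ is supported in $[-1,1]$ and has integral zero. The bound \eqref{eq:BMW} comes from the choice $T^{n+1}=e^{hR}$, where the sum has $O(e^{hR}/T)$ non-zero terms. Theorem~\ref{thm:A} follows from two estimates.

\begin{thmalph}\label{thm:B}
Let $R\geq3$ and $T\geq1$.
\begin{enumerate}[(1)]
\item We have
\[ N_T(R)=M(R)+O\big(e^{hR}T^{-2}+e^{hR/2}(R+T^{\frac{n-1}{2}})\big). \]
\item There is a constant $\kappa>0$, depending only on $X$, such that
\[ N_{2T}(R)-N_T(R)\ll e^{hR}T^{-1-\kappa/32}\qquad\text{if }\ T^{-\kappa/8}\leq T^{n+1}e^{-hR}\leq T^{\kappa/8}. \]
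\end{enumerate}
\end{thmalph}

Part (1) is classical and is recalled in Appendix~\ref{sec:Spectral}. For part (2) we cut the geodesic from $z$ to $\gamma w$ into a short and a long piece. The short pieces define about $LT$ hypersurfaces in an $n$-dimensional space, $L$ being a small power of $T$. The long pieces define about $T^n/L$ points. Let $F$ be the sum of the oscillating functions carried by the $\frac1T$-neighbourhoods of the hypersurfaces. We have to show that $|F|$ is on average much smaller than $L$ at the given points. The second moment of $F$ just fails to give this. It allows $|F|\asymp L$ on a set of measure $1/L$, which is the measure of the $\frac1T$-neighbourhood of the points. A fourth moment bound excludes this possibility.

\subsection{Concluding remarks}

Raising the short variable of a bilinear sum to a higher power is a familiar device from the work of Burgess and Karatsuba on character sums. The difficulty here lies in the quadruples of hypersurfaces which do not meet transversally. We show that these are rare without classifying their tangencies. For this we count rich planes by means of close tuples, following an idea used by Solymosi--Vu and Solymosi--T\'oth~\cite{ST06} for homogeneous sets, and combine the result with Remez's inequality. The volume computation in Lemma~\ref{lem:Pairs} is of the kind used for the pair correlation of hyperbolic angles, cf.~\cite{KK15}.

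We do not compute $\delta_X$, which depends on \L ojasiewicz exponents. Real hyperbolic spaces are not covered, since there the intersection of three horospheres lies on a whole family of horospheres.

\section{Hyperbolic spaces and lattice orbits}\label{sec:Geometry}

We introduce coordinates and show that an orbit, seen from a typical point, is well spaced. For the geometry of $X$ see \cite[\S19]{Mos73} and \cite{CDKR98}.

\subsection{Polar coordinates}

Given $o\in X$, identify $T_oX$ with $\FF^k$ and its unit sphere $S$ with the boundary of $X$. For $\theta,\theta'\in S$, move $\theta$ to $(1,0,\ldots,0)$ by an isometry fixing $o$, and let $\alpha=\alpha(\theta,\theta')\in\FF$ be the first coordinate of the image of $\theta'$. Only $\Re\alpha=\theta\cdot\theta'$ and $|\alpha|^2$ will matter, and these are well-defined polynomials. The law of cosines reads
\begin{equation}\label{eq:Cosine}
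 \cosh d(\exp_or\theta,\exp_or'\theta')=|\cosh r\cosh r'-\alpha\sinh r\sinh r'|.
\end{equation}

Let $Z=S\times[-1,1]$. For $p=(\xi,r)$ and $u=(\theta,t)$ in $S\times\RR$ put
\begin{equation}\label{eq:Sigma}
 \sigma(p,u,\lambda)=r+t+\log\Big|\frac{1-\alpha(\xi,\theta)}{2}+\lambda e^{-2t}\,\frac{1+\alpha(\xi,\theta)}{2}\Big|.
\end{equation}
Let $p,u\in Z$, $x=\exp_o(s+t)\theta$ and $y=\exp_o(s'+r)\xi$, with $s,s'$ large. Then \eqref{eq:Cosine} gives
\begin{equation}\label{eq:Distance}
 d(x,y)-s-s'=\sigma(p,u,e^{-2s})+O(e^{-2s'})
\end{equation}
whenever $|d(x,y)-s-s'|\leq1$ or $|\sigma|\leq1$.

\subsection{Close pairs in an orbit}

Let $\calF$ be a fundamental domain for $\Gamma$. For $s\geq3$ put
\[ \Lambda_o(z,s)=\{(\theta,t)\in Z:\exp_o(s+t)\theta\in\Gamma z\}. \]

\begin{lemma}\label{lem:Pairs}
Uniformly in $o$, the set $\Lambda_o(z,s)$ has $O(e^{hs})$ points, and their mutual distances are $\gg e^{-2s}$. For all $\varrho>0$,
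\[ \int_\calF\#\{u\neq u'\in\Lambda_o(z,s):|u-u'|<\varrho\}\td o\ll se^{2hs}\varrho^n. \]
\end{lemma}

\begin{proof}
Distinct points of $\Gamma z$ have distance at least some $\ell_0>0$. Hence a ball of radius $r$ contains $O(e^{hr})$ of them. This gives the first claim and allows us to assume $\varrho\leq\ell_0/4$.

Call $x=\exp_or\theta$ and $x'=\exp_or'\theta'$ \emph{close} if $|r-s|,|r'-s|<2$ and $|r-r'|,|\theta-\theta'|<\varrho$. Then $|1-\alpha|<\varrho$ and $1-|\alpha|^2\leq2(1-\Re\alpha)<\varrho^2$. By \eqref{eq:Cosine} the distance $\ell=d(x,x')$ satisfies
\[ \cosh\ell=y\sinh r\sinh r',\qquad y=|1+y_0-\alpha|,\quad y_0=\frac{\cosh(r-r')}{\sinh r\sinh r'}. \]
Suppose that $\ell>\ell_0/2$. Then $y\geq(1+c)y_0$ for a constant $c>0$. Since also $y\leq y_0+\varrho$, we get $e^{-2s}\ll y\ll\varrho$. This proves the second claim.

Now fix $x$ and $r'$, and let $\theta'$ be uniformly distributed. The density of $\alpha$ on the unit ball of $\FF=\RR^{q+1}$ is a multiple of $(1-|\alpha|^2)^{(n-q-3)/2}$. For close pairs this is $O(\varrho^{n-q-3})$, as $n-q-3\geq0$. The sphere of radius $y$ about $1+y_0$ meets the slab $0\leq1-\Re\alpha\leq\varrho^2$ in a set of area $O(y^{q-1}\varrho^2)$. Indeed, this is trivial if $y\ll\varrho^2$, and otherwise the slab stays at distance $\gg y$ from the poles. So close pairs contribute $O(y^q\varrho^{n-q-1})=O(\varrho^{n-1})$ to the density of $\log y$, and hence to that of $\ell$. Integrating over $x$ and $r'$, we see that the volume of close pairs $(x,x')$ has density $O(e^{2hs}\varrho^n)$ with respect to $\ell>\ell_0/2$.

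Let $\Phi(\ell)$ be the volume of the set of those $o$ from which two given points at distance $\ell$ are close. An invariant function of $(o,x)$ depends only on $d(o,x)$, so its integrals over $o$ and over $x$ agree. The density just estimated is therefore $A(\ell)\Phi(\ell)$. As $\Phi$ is lower semicontinuous, the bound holds for every $\ell>\ell_0/2$. By unfolding, the integral in the lemma is at most
\[ \sum_{x'\in\Gamma z\setminus\{z\}}\Phi(d(z,x'))\ll e^{2hs}\varrho^n\sum_{\substack{x'\in\Gamma z\\ d(z,x')\leq2s+4}}e^{-hd(z,x')}\ll se^{2hs}\varrho^n.\qedhere \]
\end{proof}

\section{Intersections of horospheres - non-degeneracy}\label{sec:NonDeg}

In this section we isolate the properties of the function \eqref{eq:Sigma} that are needed later.

\subsection{Non-degenerate families}

Let $\sigma_u(p)=\sigma(p,u,\lambda)$ be any real analytic function near $(p_0,u_0,0)\in\RR^n\times\RR^n\times\RR$ which vanishes at this point. Write $p=(\xi,r)\in\RR^{n-1}\times\RR$ and $v_u(p)=\nabla_\xi\sigma_u(p)$. We call $\sigma$ \emph{non-degenerate} at $(p_0,u_0)$ if the following two conditions hold nearby.
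\begin{enumerate}
\item[(N1)] We have $\partial_r\sigma=1$, and the map $u\mapsto(\sigma_u(p),v_u(p))$ has non-zero Jacobian.
\end{enumerate}
For $\lambda=0$ there is then a unique $u$ with $\sigma_u(p)=0$ and $v_u(p)=v$. We denote the hypersurface $\{\sigma_u=0\}$ by $H(p,v)$.
\begin{enumerate}
\item[(N2)] There is an analytic function $\Psi(p,v_1,v_2,v_3)\not\equiv0$ with the following property. If $\Psi\neq0$, if $v_1,v_2,v_3$ are affinely independent and if $v\notin\{v_1,v_2,v_3\}$, then $H(p,v)$ does not contain the germ of $\bigcap_{a=1}^3H(p,v_a)$ at $p$.
\end{enumerate}

\begin{proposition}\label{prop:NonDeg}
In analytic charts of $S$, the function \eqref{eq:Sigma} is non-degenerate at every $(p_0,u_0)$ with $\sigma(p_0,u_0,0)=0$.
\end{proposition}

\subsection{The Cayley transform}

Given $\theta_1\in S$, the Cayley transform identifies $S\setminus\{\theta_1\}$ with the group of Heisenberg type
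\[ \{(a,b)\in\FF^{k-1}\times\FF:|a|^2=2\Re b\}. \]
For $\xi=(a,b)$ and $\theta=(c,f)$ we have
\begin{equation}\label{eq:Cayley}
 g_\theta(\xi):=\frac{|1-\alpha(\xi,\theta)|}{|1-\alpha(\xi,\theta_1)|}=C(\theta)\,\Big|b+\bar f-\sum_la_l\bar c_l\Big|
\end{equation}
with $C(\theta)>0$. Translations, dilations and rotations of the group preserve the form of this identity, and the rotations are transitive on the sphere $|a|=1$ (see \cite{CDKR98}).

\begin{lemma}\label{lem:Fourth}
For almost every $(\xi,\theta_1,\theta_2,\theta_3)$ the following holds. If $\theta\neq\theta_1$ and $g_\theta$ is constant near $\xi$ on the level set of $(g_{\theta_2},g_{\theta_3})$ through $\xi$, then $\theta\in\{\theta_2,\theta_3\}$.
\end{lemma}

\begin{proof}
Outside a null set we can arrange that $\theta_2=(0,0)$ and $\theta_3=((1,0,\ldots,0),e)$, where $\Re e=\frac12$. The level set is given by $|b|=R_2$ and $|b+\bar e-a_1|=R_3$. Write $\theta=(c,f)$. We repeatedly use that if $|x+x_0|$ is constant for $x$ in an open subset of a sphere about $0$ in $\FF$, then $x_0=0$.

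First let $k\geq3$. Put $y=b+\bar e-a_1$, $a=(a_1,a')$ and $c=(c_1,c')$. For almost every $\xi$ none of $b$, $y$, $a'$ vanishes. On the level set, $(b,y)$ then fills an open subset of a product of two spheres, and for fixed $(b,y)$ the vector $a'$ fills an open subset of a sphere. By \eqref{eq:Cayley},
\[ g_\theta=C(\theta)\Big|B(b,y)-\sum_{l\geq2}a_l\bar c_l\Big|,\qquad B(b,y)=b(1-\bar c_1)+y\bar c_1+\bar f-\bar e\bar c_1. \]
If $c'\neq0$, multiplying $a'$ by unit scalars shows that $B$ vanishes identically. Then $1-\bar c_1=\bar c_1=0$, which is absurd. Hence $c'=0$ and $|B|$ is constant. Varying $y$, we find that either $c_1=0$ or $B(b,0)$ vanishes identically. In the first case varying $b$ gives $\theta=\theta_2$. In the second case $\theta=\theta_3$.

Now let $k=2$. For almost every $\xi$ we have $R_2\neq|e|$, and $a$ and $b+\bar e$ are linearly independent over $\RR$. On the sphere $|a|^2=2\Re b$ the equations for $g_{\theta_3}$ and $g_\theta$ are affine in $a$:
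\begin{align}
 2\,a\cdot(b+\bar e)&=|b+\bar e|^2+2\Re b-R_3^2,\label{eq:Third}\\
 2\,a\cdot((b+\bar f)c)&=|b+\bar f|^2+2|c|^2\Re b-R_4^2.\label{eq:Fourth}
\end{align}
Here the dot is the real inner product. For $b$ in an open subset of $\{|b|=R_2\}$, the hyperplane \eqref{eq:Third} cuts this sphere in a $(q-1)$-sphere of positive radius, and \eqref{eq:Fourth} holds on a non-empty open part of the latter.

We claim that \eqref{eq:Fourth} holds on the whole hyperplane. This is clear for $q\geq3$. For $q=1$ the two intersection points are $a_\pm=(b+\bar e)(G\pm i\sqrt E)$, where $G$ and $E=2\Re b/|b+\bar e|^2-G^2$ are real analytic on the circle $|b|=R_2$. At $a_\pm$ the two sides of \eqref{eq:Fourth} differ by $G_0\pm G_1\sqrt E$ with $G_0,G_1$ real analytic. Thus $G_0^2=G_1^2E$ on an arc, and so on the whole circle. Since $E<0$ where $\Re b<0$, we get $G_0=G_1=0$, and the claim follows.

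Consequently $(b+\bar f)c\wedge(b+\bar e)=0$ in $\bigwedge^2_\RR\FF$, by analyticity for all $b$ with $|b|=R_2$. The parts of this identity which are even and odd in $b$ give
\[ bc\wedge b=-\bar fc\wedge\bar e\quad(|b|=R_2),\qquad bc\wedge\bar e=b\wedge\bar fc\quad(b\in\FF). \]
Putting $b=\bar e$ in the second identity turns the first into $bc\wedge b=\bar ec\wedge\bar e$. Taking norms yields $R_2^2|\Im c|=|e|^2|\Im c|$, so $c$ is real. The second identity now forces $c=0$ or $f=e$. If $c=0$, then \eqref{eq:Fourth} gives $f=0$ and $\theta=\theta_2$. If $f=e$, then $c=\pm1$. For $c=-1$ the sum of \eqref{eq:Third} and \eqref{eq:Fourth} shows that $|b+\bar e+1|$ is constant, contrary to $\Re e=\frac12$. Hence $c=1$ and $\theta=\theta_3$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:NonDeg}}

Condition (N1) says that the mixed Hessian of $\log|1-\alpha(\xi,\theta)|$ is invertible for $\xi\neq\theta$. An isometry changes this function by a function of $\xi$ plus a function of $\theta$. As the isometries act doubly transitively on $S$, we may take $\theta=-\xi$. Now
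\[ |1-\alpha|^2=1-2\,\xi\cdot\theta+|\alpha|^2\leq4-|\xi+\theta|^2, \]
with equality for $\theta=-\xi$. So along $\theta=-\xi$ the gradient in $\xi$ vanishes and the Hessian in $\xi$ is definite. Differentiating the first of these statements shows that the mixed Hessian is invertible.

The exceptional set in Lemma~\ref{lem:Fourth} is semi-algebraic and has measure zero. It therefore lies in the zero set of a polynomial $\Psi$ which does not vanish identically on $S\times S\times S\times S$. Eliminating $r$ from the equations of the three hypersurfaces gives the level set of Lemma~\ref{lem:Fourth}. Hence $\Psi$, written in the variables $(p,v_1,v_2,v_3)$, satisfies (N2).\qed

\section{Hypersurfaces in general position - fourth moment bounds}\label{sec:Moment}

Throughout this section $n\geq4$, and $\sigma$ is any function which is non-degenerate at $(p_0,u_0)$. Choose small cubes $P\ni p_0$, $U\ni u_0$ and $V\subseteq\RR^{n-1}$ near whose closures (N1) and (N2) hold. We arrange that $v_u(p)\in V$ and that the map in (N1) is uniformly bi-Lipschitz on $U$, for $p\in P$ and small $\lambda$.

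Let $\omega$ be a real smooth function with support in $[-1,1]$ and integral zero. For a finite set $\Lambda\subseteq U$ consider
\begin{equation}\label{eq:F}
 F=\sum_{u\in\Lambda}f_u,\qquad f_u(p)=a_u(p)\,\omega(T\sigma_u(p)).
\end{equation}
The amplitudes $a_u$ are real, uniformly bounded in $C^2$, and supported in a fixed compact subset of the interior of $P$.

\begin{proposition}\label{prop:Moment}
There is a constant $0<\kappa_0\leq\frac1{16}$, depending only on $\sigma$ and the cubes, such that the following holds. Let $0<\kappa\leq\kappa_0$, let $T$ be large, $K=T^\kappa$ and $|\lambda|\leq T^{-1/n}$.
\begin{enumerate}[(1)]
\item If $\Lambda$ is $T^{-5/8}$-separated and $\#\Lambda\ll KT$, then $\|F\|_2^2\ll1+\#\Lambda/T$.
\item Suppose that
\begin{equation}\label{eq:Spaced}
 \#\{u'\in\Lambda\setminus\{u\}:|u-u'|\leq\varrho\}\leq KT\varrho^n\qquad\text{for all }u\in\Lambda,\ \varrho>0.
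\end{equation}
Then $F=F'+F''$ with $\|F'\|_4\ll K^{1/2}$ and $\|F''\|_2\ll1$.
\end{enumerate}
\end{proposition}

All estimates below are for $p$ in an arbitrary fixed compact subset of the interior of $P$. We enlarge this subset a bounded number of times without mention. Implied constants may depend on it and on $\kappa$, but exponents do not. Lebesgue measure is written $|\cdot|$, and a \emph{tuple} always consists of distinct points. Put
\[ \Lambda_\delta(p)=\{u\in\Lambda:|\sigma_u(p)|\leq\delta\}. \]
For a tuple $\bu=(u_1,\ldots,u_j)$ and a point $p$ let $v_a=v_{u_a}(p)$, $\bv=(v_1,\ldots,v_j)$ and
\[ \Delta(\bu)=\Delta(\bv)=|\nabla\sigma_{u_1}\wedge\cdots\wedge\nabla\sigma_{u_j}|=|(v_1,1)\wedge\cdots\wedge(v_j,1)|. \]
We have $\Delta(\bv,v)\asymp\Delta(\bv)\dist(v,\aff\bv)$. As $n-1\geq3$, the function $\Delta^{-1/2}$ is locally integrable for $j\leq4$, so that
\begin{equation}\label{eq:Sublevel}
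 |\{\bv\text{ bounded}:\Delta(\bv)\leq\mu\}|\ll\mu^{1/2}.
\end{equation}

\subsection{Contact of finite order}

We use three standard results, for which see \cite{Fri67}, \cite{BM88} and \cite[Chapter 5]{BE95}.

\begin{fact}\label{fact}
Let $\mathcal O$ be the ring of real functions analytic near a compact box $B$.
\begin{enumerate}[(1)]
\item (Frisch) The ring $\mathcal O$ is Noetherian.
\item (\L ojasiewicz) If $f,g\in\mathcal O$ and $g$ vanishes at the zeros of $f$ in $B$, then $|f|\gg|g|^C$ on $B$ for some $C$. If $g\not\equiv0$, then $|\{x\in B:|g(x)|\leq\mu\}|\ll\mu^c$ for some $c>0$.
\item (Remez) If $Q$ is a polynomial of degree at most $D$ and $E$ is a measurable subset of an interval $J$, then $\sup_J|Q|\leq(4|J|/|E|)^D\sup_E|Q|$.
\end{enumerate}
\end{fact}

Let $i\in\{2,3\}$. For an $i$-tuple $\bu$ and a constant $(n-i-1)$-form $\tau$ define a vector field $Y=Y_{\bu,\tau}$ by
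\[ \iota_Y(\mathrm{d}p_1\wedge\cdots\wedge\mathrm{d}p_n)=\mathrm{d}\sigma_{u_1}\wedge\cdots\wedge\mathrm{d}\sigma_{u_i}\wedge\tau. \]
The right hand side is closed, so the flow of $Y$ preserves Lebesgue measure. It also preserves each $\sigma_{u_a}$. Put $\Psi_3=\Psi$ and $\Psi_2=\int_V\Psi^2\td v_3$.

\begin{lemma}\label{lem:Type}
There are constants $l_0,C$ and a finite set of forms $\tau$ with the following property. If $\lambda=0$ and $\sigma_{u_1},\ldots,\sigma_{u_i},\sigma_u$ vanish at $p$, then with $v=v_u(p)$
\[ \max_\tau\max_{1\leq l\leq l_0}|Y_{\bu,\tau}^l\sigma_u(p)|\gg\Big|\Psi_i(p,\bv)\Delta(\bv)^2\prod_{a=1}^i|v-v_a|^2\Big|^C. \]
\end{lemma}

\begin{proof}
Suppose that $Y_{\bu,\tau}^l\sigma_u(p)=0$ for all $l\geq1$ and all forms $\tau$. Then $\sigma_u$ vanishes on the flow lines of all $Y_{\bu,\tau}$ through $p$. If $\Delta(\bv)\neq0$, these fill a neighbourhood of $p$ in $\bigcap_aH(p,v_a)$. By (N2) the right hand side is then zero. For $i=2$ one sees this by adding a generic $v_3$. Now regard both sides as functions of $(p,\bv,v)$ and apply Fact~\ref{fact}~(1) and (2).
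\end{proof}

From now on
\[ D=2l_0+2n,\qquad\eps=T^{-1/D}. \]
Then $|\lambda|\leq\eps^2$, $T\eps^n\geq1$ and $\eps^{l_0+1}\geq T^{-1/2}$. We only use widths $\delta\leq T^{-7/8}$.

\subsection{Transversal tuples}

\begin{lemma}\label{lem:Two}
Let $\varrho=|u-u'|\geq T^{-5/8}$. The set where $|\sigma_u|,|\sigma_{u'}|\leq\delta$ has measure $O(\delta^2/\varrho)$, and $\Delta(u,u')\asymp\varrho$ on it. Moreover, $\int f_uf_{u'}\ll T^{-4}\varrho^{-3}$.
\end{lemma}

\begin{proof}
The function $g=(\sigma_{u'}-\sigma_u)/\varrho$ depends only on $\xi$ and has bounded derivatives. By (N1) it satisfies $|g|+|\nabla g|\gg1$. Near the set in question we can therefore use $\sigma_u$ and $g$ as two of the coordinates, in $O(1)$ charts. This gives the first two claims. The integral becomes
\[ \varrho^{-1}\iint b\big(y,(y'-y)/\varrho\big)\,\omega(Ty)\,\omega(Ty')\td y\td y' \]
with $b$ bounded in $C^2$. As $\omega$ has a compactly supported primitive, one integration by parts in each variable finishes the proof.
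\end{proof}

Under the hypotheses of Proposition~\ref{prop:Moment}~(1) we obtain
\begin{equation}\label{eq:OffDiagonal}
 \sum_{u\neq u'}\Big|\int f_uf_{u'}\Big|\ll K^2T^{-1/8}\leq1.
\end{equation}
Since $\|f_u\|_2^2\ll1/T$, this proves part (1).

For the rest of the section assume \eqref{eq:Spaced}, which implies the hypotheses of part (1). Summing Lemma~\ref{lem:Two} over dyadic ranges of $\varrho$ gives, for all $\beta>0$,
\begin{equation}\label{eq:LowMoments}
\begin{gathered}
 \int\#\Lambda_\delta(p)\td p\ll KT\delta,\\
 \int\#\{\text{pairs in }\Lambda_\delta(p)\text{ with }\Delta\leq\beta\}\td p\ll(KT\delta)^2\beta.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:Transfer}
Let $j\leq4$, let $\calE\subseteq P\times V^j$, and let $\calE^+$ be its $\eps^{1/2}$-neighbourhood. Then
\[ \int\#\{j\text{-tuples in }\Lambda_\delta(p):\Delta(\bv)\geq\eps^{1/4},\ (p,\bv)\in\calE\}\td p\ll(KT\delta)^j|\calE^+|. \]
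\end{lemma}

\begin{proof}
Suppose that a tuple $\bu$ lies in $\Lambda_\delta(p_*)$ and has $\Delta=\Delta_*\geq\eps^{1/4}$ there. Let $B\ni p_*$ be a ball of radius $\varrho\leq\eps^{2/3}$. The differential of $\sigma_\bu=(\sigma_{u_1},\ldots,\sigma_{u_j})$ at $p_*$ has least singular value $\gg\eps^{1/4}$. On $2B$, the map $\sigma_\bu$ is therefore its affine approximation composed with a diffeomorphism whose differential is $1+o(1)$. Hence
\begin{equation}\label{eq:Local}
 |\{p\in B:|\sigma_\bu|_\infty\leq\delta\}|\ll\varrho^{n-j}\delta^j/\Delta_*.
\end{equation}
For $\varrho=\eps^{2/3}$ we have $\eps/\Delta_*=o(\varrho)$, and in the same way
\[ |\{p\in2B:|\sigma_\bu|_\infty\leq\eps\}|\gg\varrho^{n-j}\eps^j/\Delta_*. \]
Cover the range of $p$ by such balls with bounded overlap. The integral in the lemma is then $O((\delta/\eps)^j)$ times the integral of the number of tuples in $\Lambda_\eps(p)$ with $\dist((p,\bv),\calE)\ll\eps^{2/3}$. By (N1) and \eqref{eq:Spaced}, each $\eps$-cube of $\RR^{n-1}$ contains $v_u(p)$ for $O(KT\eps^n)$ points $u\in\Lambda_\eps(p)$. The last integral is thus $O((KT\eps)^j|\calE^+|)$.
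\end{proof}

\subsection{Two counting lemmas}

\begin{lemma}\label{lem:Rich}
There is a constant $c>0$ with the following property. Let $i\in\{2,3\}$, let $\eta,\rho,\beta_1\in(0,1)$ with $\rho\leq c$, and let $\beta_0\leq\rho(c\beta_1)^{2/\eta+2}$. Let $\calV\subseteq V$ be a finite set all of whose $i$-tuples have $\Delta\geq\beta_1$. Call an $i$-tuple $\bv$ \emph{rich} if more than $\rho^{-3}$ points of $\calV$ lie within $\beta_0$ of $\aff\bv$, and \emph{small} if its diameter is at most $\rho$. Then
\[ \#\{\text{rich tuples}\}\ll_\eta(\#\calV)^{i\eta}\rho^{-(i-1)^2}\#\{\text{small tuples}\}. \]
\end{lemma}

\begin{proof}
Let $\calV_l(\bv)$ be the set of points of $\calV$ within $\beta_0(c\beta_1)^{-l}$ of $\aff\bv$. Bounded points in the affine span of a tuple have barycentric coordinates $O(1/\beta_1)$. For small $c$ and $l\leq2/\eta$, every $i$-tuple $\bv'$ in $\calV_l(\bv)$ therefore satisfies
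\begin{equation}\label{eq:Nested}
 \calV_l(\bv)\subseteq\calV_{l+1}(\bv')\subseteq\calV_{l+2}(\bv).
\end{equation}
For each rich $\bv$ choose, by the pigeonhole principle, an even $l\leq2/\eta$ with $\#\calV_{l+2}(\bv)\leq(\#\calV)^\eta\,\#\calV_l(\bv)$. The set $\calV_l(\bv)$ has more than $\rho^{-3}$ points and is covered by $O(\rho^{1-i})$ sets of diameter $\rho$. By convexity it contains $\gg\rho^{(i-1)^2}(\#\calV_l(\bv))^i$ small tuples. Let $\bv$ distribute a unit mass equally among them.

Fix a small tuple $\bv'$ and a value of $l$. By \eqref{eq:Nested}, every $\bv$ which sends mass to $\bv'$ with this $l$ lies in $\calV_{l+1}(\bv')$, and the amount it sends is
\[ \ll(\#\calV)^{i\eta}\rho^{-(i-1)^2}(\#\calV_{l+1}(\bv'))^{-i}. \]
Summing over $\bv$, $l$ and $\bv'$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:Cover}
Consider a finite family of subintervals $J$ of an interval $I$, with subsets $E_J\subseteq J$ such that $|E_J|\leq\vartheta|J|$. Suppose that $E\subseteq\bigcup E_J$ and that each point of $E$ lies in at most $m$ members of the family. Then $|E|\leq8m\vartheta|I|$.
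\end{lemma}

\begin{proof}
The union of the intervals with $|E\cap J|<2m\vartheta|J|$ has a subcover of multiplicity at most two. It thus meets $E$ in measure at most $4m\vartheta|I|$. For the other intervals, $\sum|E_J|\leq\frac{1}{2m}\sum|E\cap J|\leq\frac12|E|$.
\end{proof}

\subsection{General position}

\begin{proposition}\label{prop:Position}
There are constants $C_2\leq C_3\leq C_4$ such that the following holds for $j=2,3,4$ and $K\leq W\leq\eps^{-1/(4C_j)}$. Outside a set of $p$ of measure $O(1/W)$, every $j$-tuple in $\Lambda_{W/T}(p)$ has $\Delta>W^{-C_j}$.
\end{proposition}

\begin{proof}
By \eqref{eq:LowMoments} we can take $C_2=5$. Let $j\in\{3,4\}$ and assume the claim for $i=j-1$. Put $\delta=W/T$ and $\beta=W^{-C_j}$. We shall use parameters
\[ \mu=W^{-C'},\quad\rho=\mu W^{-8},\quad m=\rho^{-3},\quad W_1=m^{2D},\quad\delta_1=W_1/T. \]
The constant $C'\geq C_i$ is fixed in the first step, and $C_j$ is then taken sufficiently large. Since $\eps^{1/4}\leq\beta$, this makes $\beta$ and $\eps$ smaller than any prescribed power of $1/W_1$. A set is \emph{negligible} if its measure is $O(1/W)$.

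\smallskip
\emph{Step 1: contact has bounded order.} By induction, outside a negligible set all pairs and all $i$-tuples in $\Lambda_\delta(p)$ have $\Delta>\mu$. By Lemma~\ref{lem:Transfer} and Fact~\ref{fact}~(2), the remaining points $p$ at which some $i$-tuple has $|\Psi_i|\leq\mu$ have measure $O(W^6\mu^c)$. We fix $C'$ so that this is negligible, and discard these points as well.

Let $p$ be one of the points left, and let $(\bu,u)$ be a $j$-tuple in $\Lambda_\delta(p)$. Setting $\lambda=0$ and moving the points by $O(\delta+|\lambda|)=O(\eps^2)$ brings us into the situation of Lemma~\ref{lem:Type}, with the same $\bv$ and $v$. The lower bound in that lemma is at least a fixed power of $\mu$. Hence
\begin{equation}\label{eq:Order}
 |Y_{\bu,\tau}^l\sigma_u(p)|\geq\eps\qquad\text{for some $l\leq l_0$ and one of the chosen forms $\tau$.}
\end{equation}

\smallskip
\emph{Step 2: few hypersurfaces are nearly tangent to an intersection.} We show that, after discarding another negligible set, every $i$-tuple $\bu$ in $\Lambda_\delta(p)$ satisfies
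\begin{equation}\label{eq:Few}
 \#\{u\in\Lambda_{\delta_1}(p):\Delta(\bu,u)\leq2\beta\}\leq m.
\end{equation}
Let $B$ be the ball of radius $\delta_1$ about a point $p'$. For a suitable constant $C$, the set $\Lambda_{C\delta_1}(p')$ contains $\Lambda_{\delta_1}(p)$ for all $p\in B$. The map $u\mapsto v_u(p')$ is injective on this set, and we denote the image by $\calV$. Outside a negligible set of $p'$ we have:
\begin{itemize}
\item $\#\calV\leq W_1^2$, by \eqref{eq:LowMoments};
\item every $i$-tuple in $\calV$ has $\Delta\geq\beta_1:=W_1^{-2C_i}$, by the induction hypothesis with $W_1^2$ in place of $W$;
\item at most $W^4W_1^i\rho^{(n-1)(i-1)}$ of these tuples have diameter at most $\rho$, by Lemma~\ref{lem:Transfer} and $K\leq W$.
\end{itemize}
Apply Lemma~\ref{lem:Rich} with $\eta=1/(36D)$ and $\beta_0=\beta^{1/2}$. We have $(\#\calV)^{i\eta}\leq\rho^{-1}$, and $(i-1)(n-i)\geq2$ because $n\geq4$. So there are $O(W^4W_1^i\rho)$ rich tuples.

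Suppose that $p\in B$ survived Step 1 and that $\bu$ violates \eqref{eq:Few} at $p$. Then more than $m$ points of $\calV$ lie within $O(\beta/\mu)$ of the affine span of the corresponding tuple in $\calV$, which is therefore rich. By \eqref{eq:Local}, a given tuple can do this only on a fraction $O((W/W_1)^i/\mu)$ of $B$. In total \eqref{eq:Few} fails on a fraction $O(W^7\rho/\mu)=O(1/W)$ of $B$. Integration over $p'$ completes this step.

\smallskip
\emph{Step 3: moving along the intersection.} Let $G$ be the set of points which have not been discarded. Fix an $i$-tuple $\bu$ and one of the forms $\tau$. Let $E=E(\bu,\tau)$ be the set of $p\in G$ for which $\bu$ lies in $\Lambda_\delta(p)$ and some further $u\in\Lambda_\delta(p)$ satisfies both $\Delta(\bu,u)\leq\beta$ and \eqref{eq:Order} with this $\tau$. We call $u$ a \emph{witness} for $p$. By Step 1 it remains to show that $\sum_{\bu,\tau}|E(\bu,\tau)|\ll1/W$.

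Let $p(t)$, $t\in I=[-\eps,\eps]$, be a flow line of $Y_{\bu,\tau}$. Let $u$ be a witness for some $p(t_0)$, and let $Q_u$ be the Taylor polynomial of degree $D$ of $\sigma_u(p(t))$ at $t_0$. On all of $I$ we have
\[ |\sigma_u(p(t))-Q_u(t)|\leq1/T,\qquad\Delta(\bu,u)\leq\beta+O(\eps)\leq2\beta. \]
By \eqref{eq:Order} and the equivalence of norms on polynomials, $\sup_I|Q_u|\gg\eps^{l_0+1}\geq T^{-1/2}$. In particular $\sup_I|Q_u|>\delta_1$. Hence $|Q_u|$ attains the value $\delta_1/2$ on every component $J$ of $\{t\in I:|Q_u|\leq\delta_1/2\}$. Remez's inequality shows that $E_J=\{t\in J:|Q_u|\leq2\delta\}$ satisfies
\[ |E_J|\ll(W/W_1)^{1/D}|J|\leq Wm^{-2}|J|. \]
As $u$ runs through all witnesses, the sets $E_J$ cover $\{t:p(t)\in E\}$. For $t\in J$ we have $u\in\Lambda_{\delta_1}(p(t))$. By \eqref{eq:Few}, each $t$ with $p(t)\in E$ therefore lies in at most $m$ of the intervals. Lemma~\ref{lem:Cover} gives
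\[ |\{t\in I:p(t)\in E\}|\ll Wm^{-1}|I|. \]
We integrate this over the initial point $p(0)$. Since the flow preserves Lebesgue measure and the functions $\sigma_{u_a}$, we obtain
\[ |E|\ll Wm^{-1}\,|\{p:\bu\text{ lies in }\Lambda_\delta(p),\ \Delta(\bu)\geq\mu/2\}|. \]
By Lemma~\ref{lem:Transfer} the sum over $\bu$ and $\tau$ is $O(Wm^{-1}(KW)^i)=O(W^7/m)=O(1/W)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Moment}~(2)}

Put $W=K^{12}$, $\mu=K^{-8}$ and $\beta=\frac12W^{-C_4}$. Choose $\kappa_0$ so small that $\beta\geq\eps^{1/4}$. Let $\mathcal B$ be the set of $p$ for which $\Lambda_{1/T}(p)$ contains a pair, triple or quadruple with $\Delta\leq\beta$. For a large constant $C$ put
\[ \chi(p)=\min\{1,CTW^{-1}\dist(p,\mathcal B)\}. \]
If $\chi(p)<1$, then $\Lambda_{W/T}(p)$ contains such a tuple with $\Delta\leq2\beta$. By Proposition~\ref{prop:Position} we have $|\{\chi<1\}|\ll1/W$.

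We claim that for $2\leq j\leq4$ and fixed positive integers $e_2,\ldots,e_j$
\begin{equation}\label{eq:Singleton}
 \sum_{j\text{-tuples }\bu}\Big|\int\chi f_{u_1}f_{u_2}^{e_2}\cdots f_{u_j}^{e_j}\Big|\ll1.
\end{equation}
Split each integral, by a smooth function of $\Delta(\bu)/\mu$, into parts with $\Delta\leq2\mu$ and $\Delta\geq\mu$. Wherever the integrand is non-zero we have $\Delta>\beta$. By Lemma~\ref{lem:Transfer} and \eqref{eq:Sublevel}, the first parts thus contribute $O(K^4\mu^{1/2})=O(1)$.

For the second parts let $Y$ be the shortest vector field with $Y\sigma_{u_1}=1$ and $Y\sigma_{u_a}=0$ for $a>1$. Then $|Y|\ll\mu^{-1}$ and $|\nabla Y|\ll\mu^{-4}$. Integrate by parts along $Y$, using the compactly supported primitive of $\omega$. The other oscillating factors are constant along $Y$, and the largest term arises when $\chi$ is differentiated. This gains a factor $O(1/(W\mu))$ over the measure of $\{|\sigma_\bu|_\infty\leq1/T,\ \Delta\geq\mu\}$. By Lemma~\ref{lem:Transfer} the second parts contribute $O(K^4/(W\mu))=O(1)$, and \eqref{eq:Singleton} follows.

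Write $n_1(p)=\#\Lambda_{1/T}(p)$, so that $\int n_1^2\ll K^2$ by \eqref{eq:LowMoments}. In the expansion of $F^4$, the terms in which some index occurs exactly once are covered by \eqref{eq:Singleton}. The other terms add up to $O(n_1^2)$. Hence $\int\chi F^4\ll K^2$. Similarly, \eqref{eq:OffDiagonal} and \eqref{eq:Singleton} give
\[ \int(1-\chi)F^2\ll1+\int(1-\chi)n_1\ll1+KW^{-1/2}\ll1. \]
We can therefore take $F'=\chi F$ and $F''=(1-\chi)F$.\qed

\section{Lattice points in thin shells - the power saving}\label{sec:Shells}

We now return to the function \eqref{eq:Sigma} and deduce the main results. Its zero set in $Z\times Z$ for $\lambda=0$ is compact. By Proposition~\ref{prop:NonDeg} it is covered by the interiors of finitely many products $P\times U$ to which Proposition~\ref{prop:Moment} applies. Let $\kappa$ be the least of the resulting constants $\kappa_0$. It depends only on $X$.

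\subsection{Cutting the geodesics}

Let $T$ and $R$ be as in Theorem~\ref{thm:B}~(2). We may assume that $T$ is large. Put $K=T^\kappa$ and define $s$, $s'$ and $H$ by
\[ e^{hs}=K^{3/4}T,\qquad s'=R-s,\qquad H=e^{hs'}. \]
Since $4\leq h\leq\frac{11}8n$ and $\kappa\leq\frac1{16}$, we have
\begin{equation}\label{eq:Parameters}
\begin{gathered}
 K^{5/8}\leq T^n/H\leq K^{7/8},\qquad e^{-2s'}\leq T^{-4/3},\\
 (KT)^{-1/2}\leq\lambda:=e^{-2s}\leq T^{-1/n}.
\end{gathered}
\end{equation}

Fix $0\leq\psi\in C_c^\infty(-1,1)$ with $\psi(0)>0$. For points $x,y$ at distance $\ell$ put
\[ \Omega(\ell)=\int_X\psi(d(x,o)-s)\,\psi(d(y,o)-s')\td o. \]
Let $|\ell-R|\leq1$. By negative curvature the integrand is supported within a bounded distance of the point of $[x,y]$ at distance $s$ from $x$. Hence $\Omega(\ell)=\Omega(R)+O(|\ell-R|)$ and $\Omega(R)\asymp1$.

Insert the factor $\Omega(d(z,\gamma w))/\Omega(R)$ into \eqref{eq:Difference}, fold the integral over $X$ to one over $\calF$, and use \eqref{eq:Distance}. These steps change the sum by
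\[ O\big(T^{-1/3}\#\{\gamma:|d(z,\gamma w)-R|\leq2/T\}\big). \]
Theorem~\ref{thm:B}~(1), with $T^{5/6}$ in place of $T$, shows that the last count is $O(e^{hR}T^{-5/6})$. As the stabilizers of $z$ and $w$ are finite, we arrive at
\begin{equation}\label{eq:Bilinear}
 N_{2T}(R)-N_T(R)\ll\int_\calF\sum_{p\in\Lambda_o(w,s')}|F_o(p)|\td o+e^{hR}T^{-7/6},
\end{equation}
where
\[ F_o(p)=\sum_{u=(\theta,t)\in\Lambda_o(z,s)}\psi(t)\,\omega(T\sigma(p,u,\lambda)). \]

\subsection{Proof of Theorem~\ref{thm:B}~(2)}

Take a fixed, sufficiently fine, smooth partition of unity in $p$, and a partition of the range of $u$ into small sets. This writes $F_o$ as a sum of $O(1)$ functions $F$ of the form \eqref{eq:F}. The Sobolev inequality on balls of radius $1/T$ gives
\[ \sum_{p\in\Lambda_o(w,s')}|F(p)|\ll\sum_{|\beta|\leq n}\int|T^{-|\beta|}\partial^\beta F|\,\nu_o, \]
where
\[ \nu_o(p)=T^n\#\{p'\in\Lambda_o(w,s'):|p-p'|\leq1/T\}. \]
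Each $T^{-|\beta|}\partial^\beta F$ is a sum of $O(1)$ functions of the form \eqref{eq:F}, with derivatives of $\omega$ in place of $\omega$. It therefore suffices to estimate $\int|F|\nu_o$ for one such function $F$.

By Lemma~\ref{lem:Pairs} and \eqref{eq:Parameters} we have $\|\nu_o\|_1\ll H$ and
\[ \int_\calF\|\nu_o\|_2^2\td o\ll T^n(H+s'H^2T^{-n})\ll H^2K^{7/8}. \]
Since $\|\nu_o\|_{4/3}^2\leq\|\nu_o\|_1\|\nu_o\|_2$ and $\calF$ has finite volume, it follows that
\[ \int_\calF\|\nu_o\|_{4/3}\td o\ll HK^{7/32}. \]

Call a point $u$ occurring in $F$ \emph{crowded} if \eqref{eq:Spaced} fails for it, and let $c_o$ be the number of crowded points. At the cost of a constant factor it is enough to test $O(\log T)$ dyadic values of $\varrho$. Lemma~\ref{lem:Pairs} then yields
\[ \int_\calF c_o\td o\ll\frac{e^{2hs}}{KT}\log^2T=K^{1/2}T\log^2T. \]
By Lemma~\ref{lem:Pairs} and \eqref{eq:Parameters}, part (1) of Proposition~\ref{prop:Moment} applies to the crowded points. Part (2) applies to the others. H\"older's inequality gives
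\[ \int|F|\nu_o\ll K^{1/2}\|\nu_o\|_{4/3}+(1+c_o/T)^{1/2}\|\nu_o\|_2. \]
The integral of the right hand side over $\calF$ is
\[ \ll HK^{23/32}+HK^{22/32}\log T\ll e^{hR}T^{-1}K^{-1/32}, \]
because $H=e^{hR}T^{-1}K^{-3/4}$. In view of \eqref{eq:Bilinear} the proof is complete.\qed

\subsection{Proof of Theorem~\ref{thm:A}}

Let $R$ be large. Put $T_*=e^{hR/(n+1)}$, $\eta=\frac{\kappa}{64(n+1)}$ and $T_0=T_*^{1-\eta}$. Choose $T_1=2^jT_0$ between $T_*^{1+\eta}$ and $2T_*^{1+\eta}$. With $R_\pm=R\pm1/T_1$ we have
\[ N_{T_1}(R_-)\leq N(R)\leq N_{T_1}(R_+),\qquad M(R_\pm)=M(R)+O(e^{hR}/T_1). \]
At the radii $R_\pm$ apply Theorem~\ref{thm:B}~(1) with $T=T_0$, and Theorem~\ref{thm:B}~(2) with $T=T_0,2T_0,\ldots,T_1/2$. This gives
\[ N(R)-M(R)\ll e^{hR}\big(T_1^{-1}+T_0^{-1-\kappa/32}\big)+e^{hR/2}T_0^{\frac{n-1}2}\ll e^{hR}T_*^{-1-\eta}. \]
Thus Theorem~\ref{thm:A} holds with $\delta_X=\eta/(n+1)$.\qed

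\appendix

\section{Estimates for spherical functions}\label{sec:Spectral}

For completeness we prove Theorem~\ref{thm:B}~(1), by the method of \cite{LP82,BMW99}.

\subsection{The transform of a ball}

Let $\varphi_t$ be the spherical function with eigenvalue $h^2/4+t^2$, where $t\geq0$, and put $I_R(t)=\int_0^R\varphi_t(r)A(r)\td r$. The following facts can be found in \cite{Koo84}. We have $|\varphi_t(r)|\ll(1+r)e^{-hr/2}$, and for $t,r\geq1$
\[ \varphi_t(r)=2\Re\Big(\mathbf c(t)e^{(it-h/2)r}\sum_{m\geq0}\Gamma_m(t)e^{-2mr}\Big), \]
where $\mathbf c(t)\ll t^{-\frac{n-1}2}$ and $\Gamma_m(t)\ll(1+m)^C$. The first bound gives $I_R(t)\ll Re^{hR/2}$. The differential equation for $\varphi_t$ gives $I_R(t)=-A(R)\varphi_t'(R)/(h^2/4+t^2)$. For $t,R\geq1$ we can therefore write
\[ I_R(t)=e^{hR/2}t^{-\frac{n+1}2}\Re\big(e^{itR}b_t(R)\big), \]
where $b_t$ and each of its derivatives are bounded uniformly in $t$.

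\subsection{Proof of Theorem~\ref{thm:B}~(1)}

Let $e(t;z,w)$ be the kernel of the spectral projection of $\Gamma\backslash X$ for the interval $[h^2/4,h^2/4+t^2]$. The pre-trace formula reads
\[ N_T(R)=\int M(R+y/T)\zeta(y)\td y+\int_{[0,\infty)}\Big(\int I_{R+y/T}(t)\zeta(y)\td y\Big)\td e(t;z,w). \]
As $\zeta$ is even and $M''(R)\ll e^{hR}$, the first term is $M(R)+O(e^{hR}T^{-2})$. The inner integral in the second term is $O(Re^{hR/2})$ for $t\leq1$. For $t\geq1$, integration by parts shows that it is
\[ O\big(e^{hR/2}t^{-\frac{n+1}2}(1+t/T)^{-n}\big). \]
The local Weyl bound $e(t;z,z)\ll_z(1+t)^n$ and the Cauchy--Schwarz inequality show that $e(\,\cdot\,;z,w)$ has total variation $O((1+t)^n)$ on $[0,t]$. Summation over dyadic ranges of $t$ finishes the proof.\qed

\end{document}
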